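\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}
\usepackage{theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\def\bC{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\rs{\mathrm{s}}
\def\ru{\mathrm{u}}
\def\ee{\mathbf{e}}
\def\ve{\varepsilon}
\def\vG{\varGamma}
\def\RH{\operatorname{RH}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\SL{\operatorname{SL}}
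\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\title{\bf Partial Linearization and Riemann--Hilbert Duality \\
of Elliptic Painlev\'{e} Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that the space of initial conditions of the elliptic Painlev\'{e} equation with
nome $p$ and step $q$ is biholomorphic to the one with nome $q$ and step $p$, by a map
that is holomorphic in the parameters and constant along solutions.
This duality is part of an $\SL_3(\bZ)$-symmetry, and leads to a Torelli theorem for the
complements of smooth anticanonical curves in nine-point blowups of the plane, regarded as
complex manifolds with a $2$-form.
No Diophantine condition is needed.
The proof approximates a neighborhood of the curve by an orbit space of a saddle point,
and then exchanges the stable and unstable curves.
As an application we find transcendental automorphisms attached to complex cubic fields.
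\end{abstract}

\section{Introduction} \label{sec:intro}
By a {\sl Sakai pair} $(X, C)$ we mean a smooth projective rational surface $X$ over $\bC$
together with a smooth connected anticanonical curve $C$ such that $C^2 = 0$.
Equivalently, $X$ is obtained from $\bP^2$ by blowing up nine points, possibly infinitely near,
on a smooth cubic, and $C$ is the strict transform of the cubic.
The open surface $Y := X \setminus C$ is called an {\sl elliptic Painlev\'{e} surface}.
It carries a nowhere vanishing holomorphic $2$-form $\omega$ with a simple pole along $C$,
which is unique up to a constant factor.
\par
In Sakai's classification \cite{Sakai} these surfaces are the spaces of initial conditions of
the elliptic Painlev\'{e} equation, which lies at the top of the hierarchy of discrete and
continuous Painlev\'{e} equations.
They form a family $Y_t = Y(\tau, \sigma, x)$ with parameters
$$
t = (\tau, \sigma, x) \in \cP := \bH \times \bC \times (E_8 \otimes \bC),
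$$
where $\bH$ is the upper half-plane.
Here $C \cong \bC/(\bZ + \bZ \tau)$, the number $\sigma$ describes the normal bundle of $C$,
and $x$ describes the remaining positions of the nine points; see \S \ref{sec:period}.
The surface depends on $\sigma$ and $x$ only modulo $\bZ + \bZ \tau$.
We say that $t$ is {\sl regular} if $x \cdot \alpha \not\in \bZ + \bZ \tau + \bZ \sigma$ for
every root $\alpha$ of $E_8$.
For regular $t$ the {\sl elliptic Painlev\'{e} equation} is a system of algebraic isomorphisms
\begin{equation} \label{eqn:painleve}
P_{\alpha} : Y(\tau, \sigma, x) \to Y(\tau, \sigma, x + \sigma \alpha), \qquad \alpha \in E_8.
\end{equation}
We write $\ee(\xi) := \exp(2 \pi \sqrt{-1} \, \xi)$ and put $p := \ee(\tau)$, $q := \ee(\sigma)$.
\par
For the sixth Painlev\'{e} equation with generic parameters, the Riemann--Hilbert correspondence
is a transcendental biholomorphism from the space of initial conditions onto an affine cubic
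surface, and it is constant along solutions; see Inaba, Iwasaki and Saito \cite{IIS}.
For its $q$-analogue the target surface has been studied by Ohyama, Ramis and Sauloy \cite{ORS}
and by Joshi and Roffelsen \cite{JR}.
In the elliptic case Lax pairs were found by Rains \cite{Rains1} and Yamada \cite{Yamada}, and
a notion of monodromy for difference equations with elliptic coefficients is due to
Krichever \cite{Krichever}.
Rains \cite{Rains2} proposed a conjectural Riemann--Hilbert correspondence between moduli spaces
of such equations, which exchanges $p$ and $q$.
The same exchange is a symmetry of the elliptic gamma function, where it is part of the
$\SL_3(\bZ)$-modularity found by Felder and Varchenko \cite{FV}.
For the Painlev\'{e} surfaces these ideas lead to the following problem.
\begin{problem} \label{prob:main}
We ask the following three questions.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
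\item[(Q1)] For $\tau, \sigma \in \bH$, is there a biholomorphism
$Y(\tau, \sigma, x) \to Y(\sigma, \tau, x)$ that is holomorphic in the parameters and
constant along the solutions of \eqref{eqn:painleve}?
\item[(Q2)] Does it extend to a symmetry under the action of $\SL_3(\bZ)$ on $(1 : \tau : \sigma)$?
\item[(Q3)] When are two elliptic Painlev\'{e} surfaces isomorphic as complex manifolds
with a $2$-form given up to scale?
\end{enumerate}
\end{problem}
\par
When the normal bundle of $C$ is torsion, $X$ is an elliptic surface, and Kodaira's logarithmic
transformations \cite[Chap.~V]{BHPV} give biholomorphisms between individual surfaces $Y_t$.
For other normal bundles there is no fibration to work with, and as far as we know all three
questions have been open.
This article answers them.
Put
$$
\cP^{\circ} := \{ \, t \in \cP \mid \sigma \in \bH, \,\,
\mbox{$p^i q^j \, \ee(x \cdot \alpha) \neq 1$ for all $i, j \in \bZ_{\ge 0}$ and all roots $\alpha$ of $E_8$} \, \}.
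$$
This is the complement of a locally finite union of hypersurfaces in $\{ \sigma \in \bH \}$.
It contains all regular parameters there, and it is symmetric in $\tau$ and $\sigma$.
\begin{theorem} \label{thm:main1}
There are biholomorphisms $\RH_t : Y(\tau, \sigma, x) \to Y(\sigma, \tau, x)$, depending
holomorphically on $t \in \cP^{\circ}$, with the following properties.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[$(\mathrm{i})$] The maps $\RH_{(\tau, \sigma, x)}$ and $\RH_{(\sigma, \tau, x)}$ are inverse
to each other.
They change the sign of the $2$-forms, normalized as in $\S \ref{sec:period}$.
\item[$(\mathrm{ii})$] For regular $t$ and $\alpha \in E_8$ we have
$\RH_{(\tau, \sigma, x + \sigma \alpha)} \circ P_{\alpha} = \RH_{(\tau, \sigma, x)}$, as maps
onto the surface $Y(\sigma, \tau, x + \sigma \alpha) = Y(\sigma, \tau, x)$.
\item[$(\mathrm{iii})$] For Lebesgue almost every $t$, the map $\RH_t$ is the only biholomorphism
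between the two surfaces.
\end{enumerate}
\end{theorem}
\par
Thus the space of solutions of the elliptic Painlev\'{e} equation is itself an elliptic
Painlev\'{e} surface, with $p$ and $q$ exchanged.
Theorem \ref{thm:main1} is deduced in \S \ref{sec:mod} from Theorem \ref{thm:mod}, which
answers (Q2) in the affirmative.
\begin{remark} \label{rem:lax}
Our construction is geometric.
We do not compute the monodromy of a Lax pair, nor do we treat the higher-dimensional moduli
spaces of \cite{Rains2}.
By (iii), however, any continuous family of biholomorphisms
$Y(\tau, \sigma, x) \to Y(\sigma, \tau, x)$ over an open subset of $\cP^{\circ}$, whatever
its origin, coincides with ours.
\end{remark}
\par
The answer to (Q3) is a Torelli theorem, which holds without exception.
The group $H_2(Y) := H_2(Y, \bZ)$ has rank $11$ and carries the intersection form, whose radical has rank $3$.
The {\sl period map} of $(Y, \omega)$ is the homomorphism $\chi : H_2(Y) \to \bC$,
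$\gamma \mapsto \int_{\gamma} \omega$.
\begin{theorem} \label{thm:main2}
For elliptic Painlev\'{e} surfaces $(Y, \omega)$ and $(Y', \omega')$ the following are equivalent.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[$(\mathrm{i})$] There is a biholomorphism $\Phi : Y \to Y'$ such that $\Phi^* \omega'$ is a
constant multiple of $\omega$.
\item[$(\mathrm{ii})$] There is an isometry $g : H_2(Y) \to H_2(Y')$ such that
$\chi' \circ g = \delta \chi$ for some $\delta \in \bC^{\times}$.
\end{enumerate}
Given $g$ and $\delta$ as in $(\mathrm{ii})$, one can choose $\Phi$ so that $\Phi^* \omega' = \pm \delta \, \omega$.
\end{theorem}
\begin{corollary} \label{cor:main}
Every elliptic Painlev\'{e} surface is biholomorphic to infinitely many others that are
pairwise non-isomorphic as algebraic varieties.
\end{corollary}
\par
The classical Torelli theorem for the {\sl pair} $(X, C)$, recalled in \S \ref{sec:period},
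requires $g$ to respect a certain rank $2$ subgroup of the radical, namely $H_1(C)$.
Theorem \ref{thm:main2} says that the open surface forgets this subgroup.
The same lattice of rank $11$ appears in the Torelli theorem of Chen and Chen \cite{CC} for
ALH gravitational instantons, which classifies metrics.
\par
We say that $(X, C)$, or its parameter $t$, is {\sl Diophantine} if there are positive constants
$K$ and $\nu$ such that $\operatorname{dist}(n \sigma, \, \bZ + \bZ \tau) \ge K n^{-\nu}$ for all
integers $n \ge 1$.
This holds for almost every $t$.
In this case the condition on $2$-forms in Theorem \ref{thm:main2}.(i) is automatic
(Lemma \ref{lem:rigid}), and we can describe the group $\Aut(Y)$ of all holomorphic automorphisms.
\begin{theorem} \label{thm:main3}
Let $(X, C)$ be Diophantine.
Then $Y$ has a non-algebraic automorphism if and only if the ratios of its nonzero periods
lie in a non-real cubic subfield of $\bC$.
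In that case $\Aut(Y)$ is an extension of $\bZ$ by a finite group; otherwise it is finite.
\end{theorem}
\par
The idea is best seen in a linear model.
Consider the saddle $(z, w) \mapsto (p z, \, q^{-1} w)$ with $|p|, |q| < 1$, and the space of
its orbits off the coordinate axes.
One end of this space can be closed up in two ways, either by the stable curve
$\bC^{\times}/p^{\bZ}$ or by the unstable curve $\bC^{\times}/q^{\bZ}$.
The first way gives the normal bundle of $C$.
If $C$ has a linear neighborhood in $X$, we may therefore remove $C$ and insert the other curve.
Arnold \cite{Arnold} proved that such a neighborhood exists in the Diophantine case, a result
applied to nine-point blowups by Brunella \cite{Brunella} and by Koike and Uehara \cite{KU}.
However, small divisors prevent us from using it on any open set of parameters.
\par
In \S \ref{sec:pl} we remove only those nonlinear terms which involve no small divisor.
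This {\sl partial linearization} approximates the neighborhood of $C$, to any finite order, by
an orbit space of a {\sl nonlinear} saddle.
It is similar in spirit to the realization of holonomies by saddle points of foliations, due to
P\'{e}rez-Marco and Yoccoz \cite{PY}.
In \S \ref{sec:exch} we carry the error of approximation past the saddle point and extend the
complex structure across the unstable curve by the Newlander--Nirenberg theorem;
compare the compactification of cylindrical ends by Haskins, Hein and Nordstr\"{o}m \cite{HHN}.
The new compact surface is again rational, and it is identified by its periods in
\S\S \ref{sec:torelli}--\ref{sec:mod}.
Throughout, homology has integer coefficients, isometries are bijective, and the lattice $E_8$ is negative definite.

\section{Sakai Pairs and Their Periods} \label{sec:period}
The material in this section is classical; see Looijenga \cite{Looijenga},
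Harbourne \cite{Harbourne} and Sakai \cite{Sakai}.
We arrange it in terms of the lattice $H := H_2(Y)$ and recall the arguments.
\par
Let $(X, C)$ be a Sakai pair.
A presentation of $X$ as an ordered sequence of nine blowups of $\bP^2$ identifies $H_2(X)$ with
the lattice having orthogonal basis $h, u_1, \dots, u_9$, where $h^2 = 1$ and $u_i^2 = -1$.
The class $[C]$ is $3 h - \sum u_i$.
Its orthogonal complement $C^{\perp}$ is the affine root lattice $Q = \bZ [C] \oplus E_8$, with simple roots
$$
\alpha_0 := h - u_1 - u_2 - u_3, \qquad \alpha_i := u_i - u_{i+1} \quad (1 \le i \le 8),
$$
where $E_8$ is spanned by $\alpha_0, \dots, \alpha_7$.
The reflections $r_0, \dots, r_8$ in these roots generate the affine Weyl group, which is the group
of all isometries of $Q$ fixing $[C]$.
\par
Since $u_9 \cdot C = 1$, the homology sequence of $(X, Y)$ gives $H_1(Y) = 0$ and an exact sequence
\begin{equation} \label{eqn:exact}
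0 \to H_1(C) \to H \to C^{\perp} \to 0,
\end{equation}
where the first map sends a cycle to the tube over it.
Let $R \subset H$ be the inverse image of $\bZ [C]$.
It is the radical of $H$, and $H/R \cong E_8$.
Comparing \eqref{eqn:exact} with the same sequence for a tubular neighborhood $U$ of $C$, we find
$R = H_2(U \setminus C)$.
We define the {\sl degree covector}
$$
d_X : R \to \bZ
$$
by requiring that $\rho \in R$ have image $d_X(\rho) [C]$ in $H_2(X)$.
It is surjective with kernel $H_1(C)$.
Note that $H$, $R$ and $\chi$ depend only on $(Y, \omega)$, whereas $d_X$ depends on the compactification.
\par
The integral of $\omega$ over a thin tube is the integral over its core of a nonzero holomorphic $1$-form
$\theta$ on $C$, the residue of $\omega$.
So $\chi$ maps $\ker d_X$ isomorphically onto the period lattice of $\theta$.
A class in $C^{\perp}$ is represented by a divisor $D$ transverse to $C$, and a lift
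$\gamma \in H$ is obtained by replacing small disks around the points of $D \cap C$ with the tube over a chain
bounded by $D|_C$.
Since $\omega$ vanishes on holomorphic curves, with the appropriate orientation of tubes we get
\begin{equation} \label{eqn:AJ}
\chi(\gamma) \equiv \mbox{the Abel--Jacobi image of $D|_C$ with respect to $\theta$}
\pmod{\chi(\ker d_X)}.
\end{equation}
\par
Let $L := \bZ e_0 \oplus \bZ e_1 \oplus \bZ e_2 \oplus E_8$ be the lattice in which
$e_0, e_1, e_2$ span the radical.
A {\sl marking} of $(X, C)$ is an isometry $m : L \to H$ such that
\begin{equation} \label{eqn:marking}
d_X(m e_0) = d_X(m e_1) = 0, \qquad d_X(m e_2) = 1, \qquad \chi(m e_1)/\chi(m e_0) \in \bH.
\end{equation}
For a marked pair we normalize $\omega$ by $\chi(m e_0) = 1$.
Its {\sl period point} is the homomorphism $t := \chi \circ m$, which we identify with
$(\tau, \sigma, x) \in \cP$ by $t(e_1) = \tau$, $t(e_2) = \sigma$ and $t(\beta) = x \cdot \beta$ for $\beta \in E_8$.
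A marking induces an isometry $\bar{m} : Q = L/\langle e_0, e_1 \rangle \to C^{\perp}$, and it is
said to be {\sl geometric} if $\bar{m}$ comes from a presentation of $X$ as a blowup of $\bP^2$.
A vector of square $-2$ in $L$ has the form
\begin{equation} \label{eqn:root}
\gamma = \alpha + n_0 e_0 + n_1 e_1 + n_2 e_2, \qquad \mbox{$\alpha$ a root of $E_8$}.
\end{equation}
We call it {\sl positive} if its image in $Q$ is a positive root, that is, if $n_2 > 0$, or if $n_2 = 0$ and $\alpha$ is positive.
By adjunction every $(-2)$-curve of $X$ lies in $Y$, and its period is zero.
In particular there is no $(-2)$-curve when $t$ is regular.
\par
A {\sl family} of Sakai pairs is a proper holomorphic submersion $\cX \to B$ with a smooth
hypersurface $\cC$, submersive over $B$, whose fibers are Sakai pairs.
We write $\cY := \cX \setminus \cC$.
Markings in a family are assumed to be locally constant, so that the period point is holomorphic on $B$.
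\begin{proposition} \label{prop:classical}
The following assertions hold.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[$(1)$] For each $t \in \cP$ there is a geometrically marked pair $(X_t, C_t, m_t)$ with period point $t$,
unique up to a unique isomorphism.
These pairs form a family over $\cP$.
\item[$(2)$] If the marking of a marked family is geometric at one point, then near that point the
family is the pullback of the family in $(1)$ by its period point.
\item[$(3)$] Any marked pair with period point $t$ is isomorphic to $(X_t, C_t)$, by an isomorphism
preserving the normalized $2$-forms.
\item[$(4)$] A marking $m$ is geometric if and only if the class of every $(-2)$-curve is
$m(\gamma)$ with $\gamma$ positive.
\end{enumerate}
\end{proposition}
{\it Proof}.
(1) Put $E := \bC/(\bZ + \bZ \tau)$.
The homomorphism $Q \to E$ induced by $t$ extends to $Q \oplus \bZ u_9$ by $u_9 \mapsto 0$.
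The images of $u_1, \dots, u_9$ are nine points of $E$, and the image of $h$ specifies a line bundle of degree $3$.
Embed $E$ in $\bP^2$ by this bundle and blow up the nine points successively on the strict transforms of $E$.
This defines $(X_t, C_t)$ holomorphically in $t$.
By \eqref{eqn:exact} and \eqref{eqn:AJ} the isometry $Q \to C_t^{\perp}$ has a unique lift to a
marking $m_t$ with period point $t$ for which $\theta$ is the standard form on $E$.
Conversely, given a geometric marking with period point $t$, there is a unique isomorphism
$C \to E$ that takes $\theta$ to the standard form and the ninth point to $0$.
By \eqref{eqn:AJ} it matches the plane embeddings and the nine points, so it extends to the surfaces.
An automorphism preserving the marking fixes $C^{\perp}$ pointwise and hence fixes $u_9$ too.
It therefore descends to $\bP^2$ and is the identity on the cubic, so it is the identity.
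\par
(2) By Kodaira's stability theorem \cite{Kodaira} a $(-1)$-curve persists, and can be contracted,
in all nearby fibers of a family.
Applying this nine times, we may carry out the identification in (1) with holomorphic parameters.
\par
(3) We use the following standard dichotomy \cite{Harbourne}.
If $\bar{m}_0$ is geometric and $0 \le i \le 8$, then either $\bar{m}_0 r_i$ is geometric, by a change
in the order of two blowups or by a quadratic transformation, or else $\bar{m}_0(\alpha_i)$ is the
class of a sum $D$ of $(-2)$-curves.
In the second case $\bar{m}_0 r_i = r_D \bar{m}_0$, where the reflection
$r_D(\gamma) := \gamma + (\gamma \cdot D) D$ is defined on $H$, fixes $R$ pointwise and preserves $\chi$.
For any marking $m$ we can write $\bar{m} = \bar{m}_0 v$, with $\bar{m}_0$ geometric and $v$ in
the affine Weyl group.
By induction on the length of $v$, a product of reflections $r_D$ turns $m$ into a geometric marking.
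The period point and the normalization of $\omega$ are unchanged, so (1) applies.
\par
(4) In a blowup of $\bP^2$ a $(-2)$-curve has positive degree or has class $u_i - u_j$ with $i < j$,
so it is a positive root.
Conversely, suppose that all $(-2)$-curves are positive for $m$, and write $\bar{m} = \bar{m}_0 v$
with $v$ as short as possible.
If $v \neq 1$, then there is an $i$ such that $v^{-1} \alpha_i$ is negative and $r_i v$ is shorter than $v$.
The class $\bar{m}_0(\alpha_i) = \bar{m}(v^{-1} \alpha_i)$ is then not a sum of $(-2)$-curves.
So $\bar{m}_0 r_i$ is geometric, contrary to the choice of $v$.
\hfill $\Box$

\section{Partial Linearization} \label{sec:pl}
In this section and the next, $(\cX, \cC)$ is a marked family of Sakai pairs over a polydisk $B$
with coordinate $s$.
We allow $B$ to be a point, and we shrink $B$ around $0$ whenever necessary.
We write $e_i$ for $m e_i$.
The numbers $\tau$, $\sigma$, $p$, $q$ are now holomorphic functions of $s$.
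\par
We begin with the linear model for a single fiber.
The normal bundle $N$ of $C$ has degree zero and so is flat.
Hence the complement $N^{\times}$ of its zero section is a quotient $\bC^2/\vG$ by a group
$\vG \cong \bZ^3$ of translations.
A smooth tubular neighborhood $U$ gives identifications $H_1(U \setminus C) = \vG$ and $R = \bigwedge^2 \vG$.
\begin{lemma} \label{lem:model}
There are linear coordinates $(\xi, \eta)$ on $\bC^2$ in which $\vG$ has the basis
$$
a = (1, 0), \qquad b = (0, 1), \qquad c = (\tau, -\sigma),
$$
where $b$ is the positive circle in a fiber of $N$, and
\begin{equation} \label{eqn:wedge}
e_0 = b \wedge a, \qquad e_1 = b \wedge c, \qquad e_2 = a \wedge c.
\end{equation}
In terms of $z := \ee(\xi)$ and $w := \ee(\eta)$, the bundle $N$ is the quotient of
$\bC^{\times} \times \bC$ by $(z, w) \mapsto (p z, \, q^{-1} w)$.
\end{lemma}
{\it Proof}.
The covector $d_X$ is the natural map $\bigwedge^2 \vG \to \bigwedge^2 (\vG/\bZ b) = H_2(C)$, whose kernel is $b \wedge \vG$.
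So the first two equations in \eqref{eqn:wedge} determine $a$ and $c$ modulo $b$.
After adding multiples of $b$ to them we have $e_2 = \pm a \wedge c$.
Let $(\xi, \eta)$ be dual to the $\bC$-basis $a, b$.
As we approach $C$, the form $\omega$ tends to a constant multiple of $d \eta \wedge d \xi$,
uniformly in the flat metric on $N^{\times}$.
The two forms therefore have the same periods on $R$, and $\chi(e_0) = 1$ shows that the constant is $1$.
Now $\chi(e_1) = \tau$ gives $\xi(c) = \tau$.
Since $\tau \in \bH$, the images of $a, c$ form a positive basis of $H_1(C)$, so $e_2 = a \wedge c$.
Finally $\chi(e_2) = \sigma$ gives $\eta(c) = -\sigma$.
\hfill $\Box$ \par\medskip
Choosing a section of $\cC \to B$, we identify $\cC$ with the quotient of $\bC^{\times} \times B$ by $z \mapsto p z$.
The description of $N$ in Lemma \ref{lem:model} holds over $B$, because two line bundles on $\cC$
that are isomorphic on every fiber are isomorphic locally over $B$.
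Let $\widetilde{\cU} \supset \bC^{\times} \times B$ be the corresponding infinite cyclic covering of a tubular
neighborhood of $\cC$ in $\cX$, and let $G$ be the covering transformation extending $z \mapsto p z$.
\begin{proposition} \label{prop:pl}
Suppose that $\sigma \in \bH$ on $B$, and let $l \ge 1$ be an integer.
There are holomorphic functions $z, w$ near $\bC^{\times} \times B$ in $\widetilde{\cU}$, inducing
the above coordinates on the normal bundle, such that
$$
(z, w) \circ G \equiv F_s(z, w) \pmod{w^{l+1}},
$$
where, for some holomorphic functions $A_1$ and $A_2$ on $\bC^2 \times B$,
\begin{equation} \label{eqn:saddle}
F_s(z, w) = \big( \, p z \{ 1 + z w A_1(z, w, s) \}, \,\, q^{-1} w \{ 1 + z w A_2(z, w, s) \} \, \big).
\end{equation}
\end{proposition}
{\it Proof}.
A closed Stein submanifold has a Stein neighborhood by Siu \cite{Siu}.
On such a neighborhood of $\bC^{\times} \times B$, Cartan's Theorem B extends $z$ and lifts the fiber coordinate of the normal
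bundle to a function $w$ vanishing on $\bC^{\times} \times B$.
We have Taylor expansions
$$
z \circ G = p z \Big( 1 + \sum_{k \ge 1} f_k(z, s) w^k \Big), \qquad
w \circ G = q^{-1} w \Big( 1 + \sum_{k \ge 1} g_k(z, s) w^k \Big),
$$
with $f_k$ and $g_k$ holomorphic on $\bC^{\times} \times B$.
If we replace $z$ and $w$ by $z (1 + u w^k)$ and $w (1 + v w^k)$, where $u$ and $v$ are holomorphic on
$\bC^{\times} \times B$, then the coefficients of index less than $k$ do not change, while
$$
f_k \mapsto f_k + q^{-k} u(p z, s) - u(z, s), \qquad
g_k \mapsto g_k + q^{-k} v(p z, s) - v(z, s).
$$
Write $f_k = \sum_{j \in \bZ} f_{k j}(s) z^j$, put
$$
u := - \sum_{j \le 0} \frac{f_{k j}(s) \, z^j}{p^j q^{-k} - 1},
$$
and define $v$ from $g_k$ in the same way.
For $j \le 0$ and $k \ge 1$ we have $|p^j q^{-k} - 1| \ge |q|^{-1} - 1 > 0$, so these series converge
on $\bC^{\times} \times B$.
The new $f_k$ and $g_k$ contain only positive powers of $z$.
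We do this for $k = 1, \dots, l$ in turn, and let $F_s$ be the map obtained by discarding the terms with $k > l$.
\hfill $\Box$
\begin{remark} \label{rem:res}
All resonances and small divisors occur among the terms $z^j w^k$ with $j, k \ge 1$, which we have kept.
They do no harm, since the property of $F_s$ that matters is that it is holomorphic at the origin.
\end{remark}

\section{Exchange of Stable and Unstable Curves} \label{sec:exch}
By a {\sl compactification} of $\cY$ we mean a family $(\cX', \cC')$ of Sakai pairs over $B$,
with a biholomorphic identification $\cX' \setminus \cC' = \cY$ over $B$, such that on each fiber
the given form $\omega$ has a simple pole along $C'$.
The main result of this section is the following.
\begin{theorem} \label{thm:exch}
Suppose that $\sigma(0) \in \bH$.
Then, after shrinking $B$, there is a compactification $(\cX', \cC')$ of $\cY$ whose degree covector is given by
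\begin{equation} \label{eqn:dprime}
d_{X'}(e_0) = 0, \qquad d_{X'}(e_1) = -1, \qquad d_{X'}(e_2) = 0.
\end{equation}
\end{theorem}
\par
We prove it in \S \ref{ss:ext}, after describing the orbit spaces of the saddle \eqref{eqn:saddle}.

\subsection{Orbit Spaces of a Saddle} \label{ss:orbit}
The order in which the constants are chosen is important.
First fix $0 < \lambda < \mu < 1$ such that $\lambda < |p|, |q| < \mu$ on the closure of $B$, and put $A := 2/\lambda$.
We use the Newlander--Nirenberg theorem \cite{NN} in the following form: there is an integer $k \ge 1$, depending only on
the dimension, such that an almost complex structure of class $C^k$ with vanishing Nijenhuis tensor
admits local holomorphic coordinates that are $C^1$ diffeomorphisms.
Fix such a $k$ for the dimension of $\cX$, and then an integer $l > k$ such that
\begin{equation} \label{eqn:l}
A^{(k+1)(k+2)} \, \mu^{l-k} \le \lambda^2.
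\end{equation}
Apply Proposition \ref{prop:pl} with this $l$, and put $F(z, w, s) := (F_s(z, w), s)$.
Shrink $B$ again so that all data extend beyond its closure.
Finally, put $D := \{ |z| < \ve, \, |w| < \ve \} \times B$.
If $\ve$ is small enough, then $F$ and its local inverse are defined near $\overline{D}$, their
first derivatives have norm at most $A$ there, and
\begin{equation} \label{eqn:hyp}
\lambda |z| \le |z_1| \le \mu |z|, \qquad \lambda |w_1| \le |w| \le \mu |w_1|,
\qquad (z_1, w_1) := F_s(z, w),
\end{equation}
whenever one of these two points lies in $\overline{D}$.
\par
Let $\sim$ be the equivalence relation on $D$ generated by $y \sim F(y)$ for $y, F(y) \in D$.
We put
$$
\cU^{\rs} := (D \setminus \{ z = 0 \})/\!\sim, \qquad \cU^{\ru} := (D \setminus \{ w = 0 \})/\!\sim.
$$
By \eqref{eqn:hyp}, $|z|$ decreases and $|w|$ increases geometrically along an orbit.
So orbit segments with endpoints in a given compact subset of $D \setminus \{ z = 0 \}$ have bounded length
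and stay in a compact subset of $D$.
It follows that $\cU^{\rs}$ is a Hausdorff complex manifold, and the same applies to $\cU^{\ru}$.
Let $\cC^{\rs} \subset \cU^{\rs}$ and $\cC^{\ru} \subset \cU^{\ru}$ be the images of $\{ w = 0 \}$ and $\{ z = 0 \}$.
They are families of elliptic curves with fibers $\bC^{\times}/p^{\bZ}$ and $\bC^{\times}/q^{\bZ}$, and
$$
\cU^{\rs} \setminus \cC^{\rs} = \cU^{\ru} \setminus \cC^{\ru} =: \cU^*.
$$
The two sets
$$
K^{\rs} := \{ \lambda \ve/2 \le |z| \le \ve/2, \,\, |w| \le \ve/2 \}, \qquad
K^{\ru} := \{ |z| \le \ve/2, \,\, \lambda \ve/2 \le |w| \le \ve/2 \}
$$
project onto neighborhoods of $\cC^{\rs}$ and $\cC^{\ru}$ respectively.
\begin{lemma} \label{lem:passage}
Every point of $K^{\rs}$ with $w \neq 0$ is the first point, and every point of $K^{\ru}$ with $z \neq 0$ is the
last point, of an orbit segment $y_0, \dots, y_n$ in $D$ with $y_0 \in K^{\rs}$ and $y_n \in K^{\ru}$.
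Writing $y_j = (z_j, w_j, s)$, we have
\begin{equation} \label{eqn:passage}
\lambda^{n+1} \ve/2 \le |w_0|, \, |z_n| \le \mu^n \ve, \qquad |z_j w_j| \le \mu^n \ve^2 \quad (0 \le j \le n).
\end{equation}
For each $i \ge 1$, the derivatives of order $i$ of $F^n$ at $y_0$ and of $F^{-n}$ at $y_n$ are $O(A^{i n})$.
\end{lemma}
{\it Proof}.
Iterate forward until $|w| \ge \lambda \ve/2$ holds for the first time, or backward until
$|z| \ge \lambda \ve/2$ holds for the first time.
The existence of the segment and the estimates \eqref{eqn:passage} then follow from \eqref{eqn:hyp}.
Let $M_i(j)$ be the norm of the $i$-th derivative of $F^j$ at $y_0$.
We have $M_1(j) \le A^j$.
For $i \ge 2$ the chain rule and induction on $i$ give $M_i(j+1) \le A M_i(j) + O(A^{i j})$, hence
$M_i(j) = O(A^{i j})$ because $A^i > A$.
The inverse map is treated in the same way.
\hfill $\Box$ \par\medskip
By \eqref{eqn:passage}, each of $w_0 \to 0$ and $z_n \to 0$ is equivalent to $n \to \infty$.
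Hence, over a compact subset of $B$,
\begin{equation} \label{eqn:end}
\mbox{a sequence in $\cU^*$ approaches $\cC^{\rs}$ if and only if it approaches $\cC^{\ru}$}.
\end{equation}

\subsection{Extension of the Complex Structure} \label{ss:ext}
By Proposition \ref{prop:pl}, we can cover $\cC^{\rs}$ by open sets on which there are holomorphic
open embeddings $\psi_i$ into $\cX$ over $B$, which extend the identification $\cC^{\rs} = \cC$ and agree with
each other up to $O(|w|^{l+1})$.
We glue them as follows.
Trivialize $\cX \to B$ smoothly, embed the fiber in a Euclidean space, average the $\psi_i$ by a
partition of unity, and retract back to the fiber.
The resulting smooth map $\psi$ is defined over $B$ and has the same $l$-jet along $\cC^{\rs}$ as each $\psi_i$.
In particular it is a diffeomorphism from a neighborhood of $\cC^{\rs}$ onto a neighborhood of $\cC$.
Let $J_0$ denote the complex structure of $\cU^{\rs}$ and $\cU^{\ru}$, and let $J_0 + S$ be the
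pullback by $\psi$ of the complex structure of $\cX$.
The smooth tensor $S$ vanishes to order $l$ along $\cC^{\rs}$.
By \eqref{eqn:end} it is defined on a punctured neighborhood of $\cC^{\ru}$.
\begin{lemma} \label{lem:ext}
The extension of $S$ by zero across $\cC^{\ru}$ is of class $C^k$.
\end{lemma}
{\it Proof}.
Lift $S$ to an $F$-invariant tensor on an open subset of $D$.
For a segment as in Lemma \ref{lem:passage} with $n$ large, we have $S = (F^{-n})^* S$ near $y_n$.
So a derivative of $S$ at $y_n$ of order at most $k$ is a sum of a bounded number of products.
Each product consists of one derivative of $S$ at $y_0$ of order at most $k$, and at most $k+2$
derivatives of $F^{\pm n}$ of order at most $k+1$.
By Lemma \ref{lem:passage} and condition \eqref{eqn:l} it is
$$
O\big( A^{(k+1)(k+2) n} \, |w_0|^{l-k} \big) = O(\lambda^{2 n}) = O(|z_n|^2).
$$
Thus on $K^{\ru}$ all derivatives of $S$ of order at most $k$ are $O(|z|^2)$ as $z \to 0$, and the lemma follows.
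\hfill $\Box$ \par\medskip
{\it Proof of Theorem $\ref{thm:exch}$}.
The almost complex structure $J_0 + S$ is of class $C^k$ on a small neighborhood $V$ of $\cC^{\ru}$.
Its Nijenhuis tensor vanishes off $\cC^{\ru}$, hence everywhere.
So it makes $V$ a complex manifold, in which $\cC^{\ru}$ is a complex hypersurface and $V \to B$ is a
holomorphic submersion.
Let $\cX'$ be obtained by gluing $V$ to $\cY$ along the holomorphic embedding
$\psi : V \setminus \cC^{\ru} \to \cY$, and put $\cC' := \cC^{\ru}$.
One implication in \eqref{eqn:end} shows that $\cX'$ is Hausdorff, and the other shows that it is proper over $B$.
It remains to examine a single fiber $(X', C')$.
\par\smallskip
{\bf Claim 1}. The form $\omega$ has a simple pole along $C'$, and $(X', C')$ is a Sakai pair.
\par\smallskip\noindent
On $K^{\rs}$, near $w = 0$, the volume form $\psi^*(\omega \wedge \overline{\omega})$ is comparable to
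$|d z \wedge d w|^2/|z w|^2$.
The former is $F$-invariant, while by \eqref{eqn:saddle} the map $F$ multiplies the latter by $1 + O(|z w|)$.
By \eqref{eqn:passage} the total factor along a segment is $1 + O(n \mu^n)$.
Hence the two volume forms are also comparable on $K^{\ru}$ near $z = 0$.
Take local holomorphic coordinates $(Z, W)$ on $X'$ with $C' = \{ Z = 0 \}$, and write $\omega = f \, d Z \wedge d W$.
They are related to $(z, w)$ by a $C^1$ diffeomorphism, so $|f|$ is comparable to $1/|z|$ and hence to $1/|Z|$.
Thus $Z f$ extends to a nowhere vanishing holomorphic function, and $K_{X'} = - C'$.
In particular all plurigenera of $X'$ vanish.
Since $H_1(Y) = 0$, we also have $b_1(X') = 0$.
Such a surface is projective, and it is rational by Castelnuovo's criterion \cite[Chaps.~IV, VI]{BHPV}.
Its Euler number is that of $Y$, namely $12$, so $(C')^2 = 0$ by Noether's formula.
\par\smallskip
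{\bf Claim 2}. Formula \eqref{eqn:dprime} holds.
\par\smallskip\noindent
In the coordinates $(\xi, \eta)$ the map $F_s$ has a lift $(\xi, \eta) \mapsto (\xi + \tau, \eta - \sigma) + O(z w)$,
which commutes with the translations $a$ and $b$.
Denote it by $c$.
These coordinates form an atlas on the fiber of $\cU^*$ with transition maps $a^{n_1} b^{n_2} c^{n_3}$, and so
define a homomorphism from its first homology group to $\bZ a \oplus \bZ b \oplus \bZ c$.
Letting $w \to 0$, we see that on a thin punctured neighborhood $U \setminus C$ this is the
identification $H_1(U \setminus C) = \vG$ of Lemma \ref{lem:model}.
On $\cU^{\ru}$ we use the coordinates $(z, \eta)$ instead.
There $a$ acts trivially, while $b$ and $c$ act on $\{ z = 0 \}$ as the translations of $\eta$ by $1$ and $-\sigma$.
Therefore the inclusion of $U \setminus C$ in a tubular neighborhood of $C'$ induces the map
$$
\vG \to H_1(C') = \bZ + \bZ \sigma, \qquad a \mapsto 0, \quad b \mapsto 1, \quad c \mapsto -\sigma.
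$$
Both spaces are homotopy equivalent to tori, so the map on $H_2$ is the exterior square of this one.
Since $\sigma \in \bH$, we have $[C'] = 1 \wedge \sigma$, and \eqref{eqn:dprime} follows from \eqref{eqn:wedge}.
\hfill $\Box$

\subsection{Prescribing the Degree Covector} \label{ss:all}
The real linear map $\chi : R \otimes \bR \to \bC$ is an isomorphism on $(\ker d_X) \otimes \bR$.
So there is a unique vector $\ell_X \in R \otimes \bR$ such that
$$
\chi(\ell_X) = 0, \qquad d_X(\ell_X) = 1.
$$
For a family we take $\ell_X$ at the central fiber.
\begin{corollary} \label{cor:all}
Let $(\cX, \cC)$ be any family of Sakai pairs over $B$, and let $d : R \to \bZ$ be a surjective
homomorphism with $d(\ell_X) > 0$.
Then, after shrinking $B$, there is a compactification of $\cY$ with degree covector $d$.
\end{corollary}
{\it Proof}.
Suppose first that $d_X, d$ are part of a basis of $R^* := \Hom(R, \bZ)$.
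Choose a basis $e_0, e_1, e_2$ of $R$ on which $d_X$ takes the values $0, 0, 1$ and $d$ takes the values $0, -1, 0$.
After changing the sign of $e_0$ if necessary, it satisfies \eqref{eqn:marking} and extends to a marking.
We have $\ell_X \equiv e_2 - d(\ell_X) e_1$ modulo $\bR e_0$.
Taking the imaginary part of $\chi(\ell_X) = 0$, we obtain $\Im \sigma = d(\ell_X) \Im \tau > 0$ at $s = 0$.
So Theorem \ref{thm:exch} applies.
\par
In general, take a direct summand of $R^*$ of rank $2$ containing $d_X$ and $d$, and let $d'$ span a complement.
After adding a multiple of $d_X$ to $d'$, we may assume that $d'(\ell_X) > 0$.
Each of the pairs $d_X, d'$ and $d', d$ is part of a basis of $R^*$.
The first case gives a compactification $\cX'$ with covector $d'$, for which $\ell_{X'}$ is a positive multiple of $\ell_X$.
We then apply the first case again, to $\cX'$ and $d$.
\hfill $\Box$

\section{Torelli Theorem and Automorphisms} \label{sec:torelli}
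\subsection{Analytic Classification} \label{ss:class}
{\it Proof of Theorem $\ref{thm:main2}$}.
If (i) holds, then $g := \Phi_*$ satisfies (ii).
Conversely, let $g$ be as in (ii).
It maps the radical onto the radical, and it maps $\ell_X$ to a nonzero real multiple of $\ell_{X'}$.
Replacing $(g, \delta)$ by $(-g, -\delta)$ if necessary, we may assume that this multiple is positive.
By Corollary \ref{cor:all} there is a compactification $(X'', C'')$ of $Y$ with degree covector $d_{X'} \circ g$.
If $m'$ is a marking of $(X', C')$, then $g^{-1} m'$ is a marking of $(X'', C'')$ with the same period point.
By Proposition \ref{prop:classical}.(3) there is an isomorphism $(X'', C'') \to (X', C')$ which pulls
$\omega'/\chi'(m' e_0)$ back to $\omega/\chi(g^{-1} m' e_0)$.
Its restriction $\Phi : Y \to Y'$ satisfies $\Phi^* \omega' = \delta \, \omega$.
\hfill $\Box$ \par\medskip
{\it Proof of Corollary $\ref{cor:main}$}.
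For a large integer $n$ we have $\sigma + n \tau \in \bH$.
The isometry of $L$ that fixes $e_0$ and $E_8$ and sends $e_1, e_2$ to $e_2 + n e_1, e_1$ shows, by
Theorem \ref{thm:main2}, that $Y(\tau, \sigma, x)$ is biholomorphic to $Y(\sigma + n \tau, \tau, x)$.
A birational map of smooth surfaces cannot contract a curve of genus one.
So an algebraic isomorphism of elliptic Painlev\'{e} surfaces induces an isomorphism of their boundary curves.
The corollary follows because $j(\sigma + n \tau) \to \infty$ as $n \to \infty$.
\hfill $\Box$

\subsection{Rigidity in the Diophantine Case} \label{ss:rigid}
We need the following theorem of Arnold \cite{Arnold}, which we state for Sakai pairs.
\begin{theorem} \label{thm:arnold}
If $(X, C)$ is Diophantine, then a neighborhood of $C$ in $X$ is biholomorphic to a neighborhood of the zero
section in the normal bundle $N$, with $C$ corresponding to the zero section.
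\end{theorem}
\par
Assertion (1) of the next lemma is a known consequence of it; cf.\ \cite{Brunella, KU}.
\begin{lemma} \label{lem:rigid}
Suppose that $(X, C)$ is Diophantine, and let $\Phi \in \Aut(Y)$.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[$(1)$] Every holomorphic function on $Y$ is constant.
\item[$(2)$] The map $\Phi_*|_R$ has determinant $1$.
If it is the identity, then $\Phi$ extends to an automorphism of $X$.
\item[$(3)$] If $\Phi_*$ is the identity on $H$, then $\Phi$ is the identity.
\end{enumerate}
\end{lemma}
{\it Proof}.
Using a flat unitary structure on $N$, we choose linear coordinates $(\xi, \eta)$ in which $\vG$ is generated
by $(0, 1)$, $(1, u)$, $(\tau, v)$ with $u, v \in \bR$.
As $N$ is not torsion, $u$ and $v$ are not both rational.
By Theorem \ref{thm:arnold} the sets $U_r := \{ \Im \eta > r \}/\vG$, for large $r$, form a basis of
punctured neighborhoods of $C$.
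The level sets of $\Im \eta$ in $U_r$ are compact.
So a holomorphic function on $U_r$ is bounded on each line $\{ \eta = \mathrm{const} \}$, and hence is independent of $\xi$.
As a function of $\eta$ it has the periods $1, u, v$, so it is constant.
This proves (1).
\par
Being proper, $\Phi$ maps some $U_{r'}$ into $U_r$.
It lifts to a map $\widetilde{\Phi}$ with $\widetilde{\Phi}(y + \gamma) = \widetilde{\Phi}(y) + T \gamma$
for $\gamma \in \vG$, where $T$ is an endomorphism of $\vG$.
The entries of the Jacobian matrix of $\widetilde{\Phi}$ are holomorphic functions on $U_{r'}$.
So $\widetilde{\Phi}$ is affine, and its linear part restricts to $T$.
Since $\Phi_*|_R = \bigwedge^2 T$ is invertible, its determinant $(\det T)^2$ equals $1$.
If $\bigwedge^2 T$ is the identity, then $T = \pm 1$, and the minus sign is impossible because
$\widetilde{\Phi}$ maps $\{ \Im \eta > r' \}$ into $\{ \Im \eta > r \}$.
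Thus $\widetilde{\Phi}$ is a translation, and $\Phi$ extends biholomorphically across $C$.
This proves (2), and (3) follows from (2) and Proposition \ref{prop:classical}.(1).
\hfill $\Box$

\subsection{Complex Cubic Fields} \label{ss:cubic}
{\it Proof of Theorem $\ref{thm:main3}$}.
Fix a marking.
Since $N$ is not torsion, $\chi$ is injective on $R$, and $\mathbb{K} := \bQ + \bQ \tau + \bQ \sigma$
has dimension $3$ over $\bQ$.
By Lemma \ref{lem:rigid}.(1) we have $\Phi^* \omega = \delta(\Phi) \, \omega$ for a homomorphism
$\delta : \Aut(Y) \to \bC^{\times}$, so that $\chi \circ \Phi_* = \delta(\Phi) \chi$.
\par
If $\delta(\Phi) = 1$, then $\Phi_*$ is trivial on $R$, and $\Phi$ is algebraic by Lemma \ref{lem:rigid}.(2).
If in addition $\Phi_*$ is trivial on $H/R$, then each $\Phi_* \gamma - \gamma$ is an element of $R$ with period zero,
so $\Phi$ is the identity by Lemma \ref{lem:rigid}.(3).
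Hence $\ker \delta$ embeds in the finite group of isometries of $E_8$.
\par
Suppose that $\delta := \delta(\Phi) \neq 1$.
Multiplication by $\delta$ is an automorphism of $\chi(R) \cong \bZ^3$ with determinant $1$, so $\delta \not\in \bQ$.
As $\mathbb{K}$ is a vector space over $\bQ(\delta)$ containing $1$ and $\tau$, we see that
$\mathbb{K} = \bQ(\delta)$ is a non-real cubic field and that $\delta$ is a unit of norm $1$ in it.
Such units form an infinite cyclic group.
In particular $\delta$ is not a root of unity.
So $\Phi$ is not algebraic, for an algebraic automorphism acts on $C$ and multiplies the residue $\theta$ by a root of unity.
Moreover some power $\Phi^n$ is trivial on $H/R$.
Then $(\delta^n - 1) \chi(H) \subset \chi(R)$, so $\chi(H) \subset \mathbb{K}$.
\par
Conversely, suppose that $\chi(H)$ lies in a cubic field, which must be $\mathbb{K}$.
There is an integer $n \ge 1$ such that $n \, \mathcal{O}_{\mathbb{K}} \, \chi(H) \subset \chi(R)$.
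Take a unit $\delta \equiv 1 \bmod n$ of infinite order, and put
$$
g(\gamma) := \gamma + (\chi|_R)^{-1} \big( (\delta - 1) \chi(\gamma) \big), \qquad \gamma \in H.
$$
Then $g$ is an isometry, whose inverse is given by the same formula with $\delta^{-1}$, and $\chi \circ g = \delta \chi$.
Theorem \ref{thm:main2} yields an automorphism $\Phi$ with $\delta(\Phi) = \pm \delta \neq 1$.
\hfill $\Box$
\begin{example} \label{ex:cubic}
Let $\tau \in \bH$ be the root of $\tau^3 = \tau + 1$, and take $t = (\tau, \tau^2, 0)$.
The surface $X_t$ is obtained from the Weierstrass cubic $\bC/(\bZ + \bZ \tau) \subset \bP^2$ by blowing up
eight times at the origin and once at $-\tau^2$.
It is Diophantine by Liouville's inequality.
Here $\chi(H) = \chi(R) = \bZ[\tau]$, so the last part of the proof works with $\delta = \tau$, a unit of norm $1$.
Thus $Y_t$ has no nonconstant holomorphic function, but it has a transcendental automorphism $\Phi$
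with $\Phi^* \omega = \tau \, \omega$, where $|\tau| < 1$.
\end{example}

\section{Modularity and Duality} \label{sec:mod}
Let $\cG$ be the group of isometries of $L$ having determinant $1$ on the radical.
Thus
$$
\cG \cong (E_8 \otimes \bZ^3) \rtimes (\SL_3(\bZ) \times W(E_8)),
$$
where $W(E_8)$ is the finite Weyl group.
For $t \in \cP$ and $g \in \cG$ with $t(g e_0) \neq 0$, we put $t^g := (t \circ g)/t(g e_0)$.
We denote by $\omega_t$ the normalized $2$-form on $Y_t$.
\begin{theorem} \label{thm:mod}
For each $g \in \cG$ there is an open subset $\cP_g$ of $\{ t \in \cP \mid t^g \in \cP \}$, containing all its
regular points, over which there is a unique holomorphic family of biholomorphisms
$\Phi_g(t) : Y_t \to Y_{t^g}$ such that
\begin{equation} \label{eqn:mark}
\Phi_g(t)_* \circ m_t \circ g = m_{t^g}.
\end{equation}
Wherever the terms are defined, these maps satisfy
\begin{equation} \label{eqn:cocycle}
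\Phi_g(t)^* \omega_{t^g} = t(g e_0)^{-1} \, \omega_t, \qquad
\Phi_{g'}(t^g) \circ \Phi_g(t) = \Phi_{g g'}(t).
\end{equation}
\end{theorem}
{\it Proof}.
Let $t \in \cP$ with $t^g = (\tau', \sigma', x') \in \cP$, and identify $L$ with $H$ by $m_t$.
Let $d : R \to \bZ$ take the values $0, 0, 1$ on $g e_0, g e_1, g e_2$.
Since $d - d(\ell_X) d_X$ vanishes at $\ell_X$, it is a linear combination of $\Re \chi$ and $\Im \chi$.
Hence
$$
\Re \chi \wedge \Im \chi \wedge d = d(\ell_X) \, \Re \chi \wedge \Im \chi \wedge d_X.
$$
Evaluating both sides on $g e_0 \wedge g e_1 \wedge g e_2 = e_0 \wedge e_1 \wedge e_2$, we get
$|t(g e_0)|^2 \Im \tau' = d(\ell_X) \Im \tau$, so $d(\ell_X) > 0$.
By Corollary \ref{cor:all}, near $t$ the family $\cY$ has a compactification $(\cX', \cC')$ with covector $d$.
On it, $m_t g$ is a marking with period point $t^g$.
By Proposition \ref{prop:classical}.(2) and (4), a family satisfying \eqref{eqn:mark} exists near $t$, provided that
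\begin{equation} \label{eqn:pos}
\mbox{the class of every $(-2)$-curve in $Y_t$ is $m_t(g \gamma)$ with $\gamma$ positive}.
\end{equation}
This condition is vacuous when $t$ is regular.
\par
Let $\cP_g$ be the set of all points near which such a family exists.
By Lemma \ref{lem:rigid}.(3) two local families agree at every Diophantine parameter.
These parameters are dense in $\cP$, so the local families are unique and glue together.
Equations \eqref{eqn:cocycle} hold at Diophantine parameters by \eqref{eqn:mark} and Lemma \ref{lem:rigid},
and then everywhere by continuity.
\hfill $\Box$ \par\medskip
{\it Proof of Theorem $\ref{thm:main1}$}.
Define an involution $\iota \in \cG$ by
$$
\iota(e_0) = - e_0, \qquad \iota(e_1) = - e_2, \qquad \iota(e_2) = - e_1, \qquad
\iota(\beta) = - \beta \quad (\beta \in E_8).
$$
Then $t^{\iota} = (\sigma, \tau, x)$, and we put $\RH_t := \Phi_{\iota}(t)$.
We first check that $\cP^{\circ} \subset \cP_{\iota}$.
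Let $t \in \cP^{\circ}$ and let $m_t(\gamma)$ be the class of a $(-2)$-curve, with $\gamma$ as in \eqref{eqn:root}.
We have $n_2 \ge 0$, as $m_t$ is geometric.
The equation $t(\gamma) = 0$ gives $p^{n_1} q^{n_2} \, \ee(x \cdot \alpha) = 1$, so $n_1 < 0$ by the definition of $\cP^{\circ}$.
The coefficient of $e_2$ in $\iota(\gamma)$ is $- n_1 > 0$.
Thus $\iota(\gamma)$ is positive and condition \eqref{eqn:pos} holds.
\par
Assertion (i) follows from \eqref{eqn:cocycle}.
For assertion (ii), let $T_{\alpha}, T_{\alpha}' \in \cG$ fix the radical pointwise and act on $\beta \in E_8$ by
$$
T_{\alpha}(\beta) = \beta + (\alpha \cdot \beta) e_2, \qquad T_{\alpha}'(\beta) = \beta + (\alpha \cdot \beta) e_1.
$$
They translate $x$ by $\sigma \alpha$ and by $\tau \alpha$ respectively.
For regular $t$, the marking $m_t T_{\alpha}$ of $X_t$ is geometric and differs from $m_t$ by a translation
in the affine Weyl group.
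The resulting algebraic isomorphism $\Phi_{T_{\alpha}}(t)$ is Sakai's definition \cite{Sakai} of the map $P_{\alpha}$.
On the other hand, translating $x$ by $\tau \alpha$ changes neither the cubic nor the nine points, but only the marking,
so $\Phi_{T_{\alpha}'}$ is the identity map.
Since $T_{\alpha} \iota = \iota T_{\alpha}'$, the second equation in \eqref{eqn:cocycle} gives
$$
\RH_{(\tau, \sigma, x + \sigma \alpha)} \circ P_{\alpha} = \Phi_{T_{\alpha} \iota}(t)
= \Phi_{T_{\alpha}'}(t^{\iota}) \circ \RH_t = \RH_t.
$$
\par
Finally, almost every $t$ is Diophantine and injective as a homomorphism $L \to \bC$.
For such a $t$ the periods do not lie in a cubic field.
So by the proof of Theorem \ref{thm:main3} every $\Phi \in \Aut(Y_t)$ satisfies $\chi \circ \Phi_* = \chi$.
It follows that $\Phi_*$ is the identity, and so is $\Phi$ by Lemma \ref{lem:rigid}.(3).
This proves assertion (iii).
\hfill $\Box$

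\end{document}
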